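\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Conjecture}[equation]{Conjecture}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem{Question}[equation]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title[Point sets with many rich lines]{On the structure of point sets with many rich lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $n$ points in the complex plane span $\delta n^2$ lines with at least three points, then a positive fraction of them lie on a cubic curve or in a projective image of a grid of bounded dimension and size $O(n)$. No bound on the number of collinear points is assumed. For lines with at least four points only grids occur, in any ambient dimension, and consequently some line contains polynomially many points. We also deduce the polynomial form of a conjecture of Elekes and Szab\'o.
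\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a set of $n$ points in $\C^d$, and call a line \emph{$r$-rich} if it passes through at least $r$ of them. We ask what $P$ looks like when $r\ge3$ is fixed and the number of $r$-rich lines has order $n^2$.

The basic upper bound comes from the Szemer\'edi--Trotter theorem, whose complex version is due to T\'oth and Zahl.

\begin{Theorem}[\cite{SzeTro,Tot,Zah1}]\label{thm:ST}
There are $O(n^{2/3}l^{2/3}+n+l)$ incidences between $n$ points and $l$ lines in $\C^2$.
\end{Theorem}

Thus there are $O(n^2/r^3+n/r)$ rich lines. The $d$-dimensional grid has about $n^2/r^{d+1}$ of them. Dvir and Gopi \cite{DviGop} proposed that a set with many more has to concentrate on a flat, and Hablicsek and Scherr proved the following (see \cite{Zah2} for $\C^d$).

\begin{Theorem}[\cite{HabSch}]
If $n$ points in $\R^d$ span at least $K_dn^2/r^{d+1}$ lines that are $r$-rich, then some hyperplane contains $\Omega_d(n/r^{d-1})$ of the points.
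\end{Theorem}

Behind such statements lies the expectation that rich lines come from grids. Concentration on flats cannot fully express this, because a generic projection moves any configuration into the plane and keeps all its rich lines. For $r=3$ there is also a second source of examples, the group law on a cubic curve. A projected $d$-dimensional grid has only $O(n^{1/d})$ points on a cubic, and this led Elekes and Szab\'o to the following strong form of their conjecture on triple lines.

\begin{Conjecture}[{\cite[\S2]{EleSza}}]\label{conj:ES}
If $n$ points in the plane span at least $\delta n^2$ lines that are $3$-rich, then a possibly reducible cubic contains $cn^{\alpha}$ of the points, where $c,\alpha>0$ depend only on $\delta$.
\end{Conjecture}

Similarly, Erd\H{o}s asked how many collinear points are forced by $\delta n^2$ lines that are $4$-rich \cite[Problem 102]{Blo}. Elekes and Szab\'o treated sets lying on a curve of bounded degree, and Green and Tao \cite{GreTao} described the real sets with very few ordinary lines. The closest result to ours is the following recent theorem.

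\begin{Theorem}[\cite{Cub}]\label{thm:bounded}
If $n$ points in the plane, at most $k$ of them on a line, span at least $\delta n^2$ lines that are $3$-rich, then an irreducible cubic contains $\Omega_{\delta,k}(n)$ of the points.
\end{Theorem}

The bound on collinear points excludes the grids. In this paper we remove it, and show that grids and cubics are the only sources of quadratically many rich lines.

\section{Main results}

A \emph{grid} of rank $e$ and size $N_1\cdots N_e$ in an abelian group is a set of the form $\{x_0+t_1x_1+\dots+t_ex_e: t_i\in\Z,\ 0\le t_i<N_i\}$. A \emph{projected grid} in $\PP^d(\C)$ is the set of points represented by the non-zero vectors of a grid in $\C^{d+1}$. Examples are the linear images of $\{1,\dots,N\}^e$ and the rational points of bounded height.

\begin{Theorem}\label{thm:main}
For every $\delta>0$ there is a constant $K$ with the following property. Let $P$ be a set of $n$ points in $\PP^2(\C)$ spanning at least $\delta n^2$ lines that are $3$-rich. Then some subset $P'\subseteq P$ spans at least $n^2/K$ such lines, and either
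\begin{itemize}
\item $P'$ lies on a cubic curve, or
\item $P'$ lies in a projected grid of rank at most $K$ and size at most $Kn$.
\end{itemize}
In both cases a cubic contains a set of $N\ge n^{1/K}/K$ points of $P$ spanning at least $N^2/K$ lines that are $3$-rich. In particular, Conjecture~\ref{conj:ES} is true.
\end{Theorem}

For richer lines the cubics disappear.

\begin{Theorem}\label{thm:four}
For every $\delta>0$ there is a constant $K$, independent of $d$, with the following property. If $n$ points in $\PP^d(\C)$ span at least $\delta n^2$ lines that are $4$-rich, then at least $n/K$ of them lie in a projected grid of rank at most $K$ and size at most $Kn$, and at least $n^{1/K}/K$ of them are collinear.
\end{Theorem}

\begin{Remark}
The grids $\{1,\dots,N\}^e$ show that the exponent $1/K$ must tend to zero with $\delta$. Hence the answer to the question of Erd\H{o}s is a power of $n$. Our proof gives no explicit value of $K$.
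\end{Remark}

The proof has three stages. We first show that a counterexample cannot degenerate at a valuation. A height argument over function fields then produces additive structure at small scales. Finally we look at the largest scale at which this structure is still dense. There the configuration turns out to be rigid and defined over a number field, and this propagates to the whole set.

We do not use Theorem~\ref{thm:bounded}, although realizations of triple systems and rigidity also appear in \cite{Cub}, and earlier in \cite{DGOS}. That dense arrangements are locally dense is an idea of Solymosi \cite{Sol}. Our use of triangular grids follows \cite{EleSza,GreTao}, and the determinant in Section~\ref{sec:small} is modelled on \cite{BomPil}.

Besides Theorem~\ref{thm:ST}, we use the Besicovitch covering theorem, the Pl\"unnecke--Ruzsa inequalities and Ruzsa's covering lemma \cite{TaoVu}, basic facts on heights and units \cite{BomGub}, and the following results.

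\begin{Theorem}\label{thm:tools}
Let $X,Y$ be finite subsets of a torsion-free abelian group.
\begin{enumerate}
\item[(a)] (Balog--Szemer\'edi; see \cite{EleRuz,TaoVu}.) If $|X|,|Y|\le m$ and $\Omega(m^2)$ pairs in $X\times Y$ have only $O(m)$ sums, then $\Omega(m^2)$ of these pairs lie in a product $X'\times Y'$ with $|X'+Y'|=O(m)$.
\item[(b)] (Freiman; see \cite{Bil,TaoVu}.) If $|X+X|=O(|X|)$ and $t$ is fixed, then $X\subseteq\pi(Q)$, where $Q\subset\Z^e$ is a box centred at the origin, $e=O(1)$, $|Q|=O(|X|)$, and $\pi$ is a homomorphism that is injective on the $t$-fold dilate of $Q$.
\item[(c)] (\cite{FurKat}.) If $N$ is large in terms of $\delta$ and $h$, then every subset of $\{1,\dots,N\}^2$ of density $\delta$ contains a homothetic copy of $\{1,\dots,h\}^2$.
\item[(d)] (\cite{SSZ}.) Between $n$ points and $l$ irreducible curves of bounded degree in $\C^2$, no two of which share three points, there are $O_\eps(n^{3/5+\eps}l^{4/5}+n+l)$ incidences.
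\item[(e)] (\cite{Ele,PRRW}.) If $n$ invertible maps $x\mapsto\alpha x+\beta$ of $\C$ give $\Omega(n^3)$ solutions of $g_1^{-1}g_2=g_3^{-1}g_4$, then $\Omega(n)$ of the points $(\alpha,\beta)$ are collinear.
\end{enumerate}
\end{Theorem}

\begin{Question}
Can the exponent in Theorem~\ref{thm:four} be taken of order $1/\log(1/\delta)$, as in the grid examples?
\end{Question}

\section{Proof of the main theorems}

\subsection{Conventions}

A \emph{system} is a set $T\subseteq A\times B\times C$ of triples which has a \emph{realization}: an injective map from its points to a projective plane over a field of characteristic zero, under which the triples are collinear and span distinct lines. The \emph{classes} $A,B,C$ are finite and disjoint, and every point belongs to a triple. The number of points is usually denoted by $n$. Every system has a complex realization, and two points lie in at most one triple.

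A \emph{homomorphism} is a map $\phi$ from the points to a torsion-free abelian group with $\phi(a)+\phi(b)+\phi(c)=0$ for all triples. A system is \emph{additive} if it has a homomorphism that is injective on each class. Both main theorems will follow from the next statement.

\begin{Theorem}\label{thm:add}
For every $\delta>0$ there is $\kappa>0$ such that every system with $n$ points and at least $\delta n^2$ triples has an additive subset of size at least $\kappa n^2$.
\end{Theorem}

We argue with sequences. All objects depend on a suppressed index unless they are called \emph{fixed}, and the symbols $O$, $o$, $\ll$, $\asymp$, $\to$ refer to a non-principal ultrafilter on the indices. A system is \emph{dense} if $n\to\infty$ and $|T|\gg n^2$. A subset of $T$ is \emph{large} if it has $\gg|T|$ elements. A dense system is \emph{wild} if it has no large additive subset. Large subsets of wild systems are wild, and we must show that wild systems do not exist. The following remarks will be used repeatedly.

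(P1) A statement proved for all sequences holds with uniform constants over a family, since we may choose a worst member for each index. The same applies to the choice of a fixed finite subset of $\Qb$.

(P2) If every large subset of $T$ has a large subset with some property, then for fixed $\eps>0$ boundedly many disjoint subsets with that property cover all but $\eps|T|$ triples. Indeed, choose such subsets greedily. If their proportions summed to less than one, a diagonal argument would give a large set disjoint from all of them.

(P3) If $\gg n^2$ distinct pairs of points satisfy $\phi(p)=\psi(q)$, for any functions $\phi,\psi$, then $\gg n^2$ of them have the same value. This is because values taken at most $\eps n$ times account for at most $\eps n^2$ pairs.

(P4) Put $\sigma(T)=|T|/(|A||B||C|)^{2/3}$. Since $|T|$ is at most the product of any two class sizes, we have $\sigma\le1$, and $\sigma\gg1$ if and only if $|T|\gg n^2$. Deleting a point whose degree is less than half the average in its class does not decrease $\sigma^3|T|$. So a dense system can be \emph{pruned} to a large subset with all degrees $\gg n$, without decreasing $\sigma$.

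(P5) Suppose that $T$ is partitioned into sets $T_i\subseteq A_i\times B_i\times C_i$, and that no pair of points from different classes occurs in two of these boxes. By H\"older's inequality, $\sum(|A_i||B_i||C_i|)^{2/3}\le(|A||B||C|)^{2/3}$. If $T$ is dense, then all but $\eps|T|$ triples therefore lie in sets with $|T_i|\gg_\eps(|A_i|+|B_i|+|C_i|)^2$.

(P6) Suppose that at every complex point of a constructible set defined over $\Q$, one of finitely many given functions, rational over $\Q$, takes an algebraic value. Then one of them always takes a value in a fixed finite subset of $\Qb$. Indeed, a countable cover by constructible sets has a finite subcover.

Given a realization, choose a \emph{lift} $\tilde p$, that is, a representing vector, for each point $p$. Each triple satisfies a relation $\lambda_a\tilde a+\lambda_b\tilde b+\lambda_c\tilde c=0$ with non-zero coefficients depending on the triple. We call their quotients the \emph{ratios}. The realized system is \emph{linear} if the lifts can be chosen so that all ratios are $1$. Linear systems are additive. If the ratios take boundedly many values, then a large subset is linear.

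A \emph{solution} is a scalar function $f$ on the points with
\[\lambda_af(a)+\lambda_bf(b)+\lambda_cf(c)=0\]
for all triples. Linear forms give solutions. We call $f$ \emph{unbalanced} on a triple, with respect to a valuation, if $|\lambda_bf(b)|\ne|\lambda_cf(c)|$.

Let $\cX_s$ consist of the systems having a realization in which $s$ of the classes are collinear. We shall show, for $s=2,1,0$ in turn, that $\cX_s$ has no wild member. A \emph{$1$-realization} is one in which $A$ is collinear, and a \emph{$0$-realization} is arbitrary.

\subsection{Cubics}

In this subsection and the next, systems come with complex realizations. A triple \emph{lies on} a reduced cubic if its points are smooth points of the cubic and its line is not a component. By the group law, collinearity is then expressed by a vanishing sum in $\C$, in $\C^*$ or in an elliptic curve, once the component containing each class is specified. For a reducible cubic, the group coordinate on a component is a projective coordinate sending its singular points to $\{\infty\}$ or to $\{0,\infty\}$. Lifting the at most two finite cyclic factors of a finitely generated subgroup to $\Z$, we see that a system on a cubic has a large additive subset.

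The \emph{track} of a smooth point is its component together with the set of singular points on that component. A cubic is \emph{general} if it is not a union of three concurrent lines. Any two tracks of a triple determine a general cubic.

\begin{Lemma}\label{lem:tracks}
Consider systems with $O(m)$ points, where $m$ is sufficiently large.
\begin{enumerate}
\item[(a)] Let two systems lie on cubics. If $X$ is a set of common points whose two tracks differ, each of degree at least $\Delta$ in both systems, then $|X|\Delta^2\ll m^{17/6}$.
\item[(b)] Assign one track to each point, and let $t_\Gamma$ count the triples lying on a general cubic $\Gamma$ with the assigned tracks. Then $\sum t_\Gamma^{3/4}\ll m^{3/2}$. In particular, $\sum t_\Gamma\gg m^2$ implies $\max t_\Gamma\gg m^2$.
\item[(c)] If $t\ge m^{2-1/40}$, then $O(m^{3/2}t^{-3/4})$ general cubics carry $t$ or more triples of a given system.
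\end{enumerate}
\end{Lemma}

\begin{proof}
(a) At the cost of constants we may specify all components. By B\'ezout's theorem we may assume that $X$ lies on a common line or conic. A point $y$ in a second class of the first system defines a M\"obius map $h_y$ from this component to that of the third class, and similarly we get maps $h'_{y'}$. The two families lie in cosets of one-parameter groups with different sets of fixed points. These groups intersect trivially, so the $O(m^2)$ maps $h'_{y'}h_y^{-1}$ are distinct. Their graphs have $\gg|X|\Delta^2$ incidences with $O(m^2)$ points. Apply Theorem~\ref{thm:tools}(d).

(b) Let $m_e$ count the points with track $e$. An irreducible cubic, or a conic with a line, is determined by its non-linear track $e$, and $t_\Gamma\le m_e^2$. For a triangle with tracks $e,f,g$ we have $t_\Gamma^{3/4}\ll(m_em_fm_g)^{1/2}$. Regard these tracks as edges joining their two singular points, and apply $\operatorname{tr}Z^3\le(\operatorname{tr}Z^2)^{3/2}$ to the symmetric matrix $Z$ with entries $m_e^{1/2}$.

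(c) Take $q\le m^{1/40}$ such cubics, and for each keep at least $t/2$ triples with all degrees $\gg t/m$. By (a), only $O(m^{14/15})$ points receive two tracks. They lie in $o(t)$ triples, so (b) gives $q\ll m^{3/2}t^{-3/4}\le m^{3/160}$. The restriction on $q$ is therefore vacuous.
\end{proof}

\begin{Lemma}\label{lem:shape}
A dense additive system has a large subset which is linear or lies on a general cubic.
\end{Lemma}

\begin{proof}
By Theorem~\ref{thm:tools}(a),(b) we may assume that $\phi(A)$ and $\phi(B)$ lie in a grid of bounded rank and size $O(n)$. Cut it into progressions of fixed large length along its longest side, and apply Theorem~\ref{thm:tools}(c). For any fixed $h$ we get an element $e\neq0$ such that for a large set of triples $(a_0,b_0,c_0)$ the points $a_i=\phi^{-1}(\phi(a_0)+ie)$, and likewise $b_j$ and $c_l$, exist for $|i|,|j|,|l|\le h$ and form triples whenever $i+j+l=0$.

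If $i+j+l=0$, the nine points with indices within $1$ of $i,j,l$ respectively form the intersection of two triples of lines. By the Cayley--Bacharach theorem, a cubic through eight of them contains the ninth. Choose a cubic through the nine points around $(0,0,0)$ and through $b_2$. The centres $(0,1,-1)$, $(1,0,-1)$, $(-1,1,0)$ show that it contains $c_{-2},a_2,a_{-2}$, and continuing in this way it contains all the points.

The cubic is reduced, since the triples span many lines. It has at most three singular points and three linear components. After moving the centre and replacing a large $h$ by $10$, all our triples therefore lie on it. Each class then lies on one component and forms a progression in the group coordinate. The points $a_i$ determine their component. In the reducible case they also determine the M\"obius map $a_i\mapsto a_{i+1}$, whose fixed points are the singular points. So the track of $a_0$ depends only on $a_0$, and similarly for $b_0$ and $c_0$.

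If a large set of these cubics are general, apply Lemma~\ref{lem:tracks}(b). Otherwise, by (P3), we may assume that they consist of three lines through one common point $[v]$. Choose lifts with $a_i=[\tilde a_0+iv]$, and similarly in the other classes. Reducing modulo $v$ shows that all the triples $(a_i,b_j,c_l)$ with a given centre have the same coefficients. Hence $i\lambda_a+j\lambda_b+l\lambda_c=0$ whenever $i+j+l=0$, and the ratios are $1$.
\end{proof}

\begin{Lemma}[Elekes \cite{Ele}]\label{lem:X2}
No member of $\cX_2$ is wild.
\end{Lemma}

\begin{proof}
After discarding $O(n)$ triples and pruning, let $a=(x,0)$, let $b$ be the point at infinity in direction $(y,1)$, and let $c=(c_1,c_2)$ with $c_2\ne0$. Collinearity says $x=g_c(y):=c_1-c_2y$. By Cauchy--Schwarz, for $\gg n^2$ pairs $c,c'$ the map $g_c^{-1}g_{c'}$ takes $\gg n$ points of $B$ into $B$. By Theorem~\ref{thm:ST} there are only $O(n)$ such maps. Theorem~\ref{thm:tools}(e) now gives $\gg n$ collinear points of $C$, so a large subset lies on a cubic.
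\end{proof}

\subsection{Linear systems}

Two sets of vectors of size $\asymp m$ are \emph{close} if their sumset has size $O(m)$. They are \emph{similar} if a dilate of one is close to the other. Both relations are transitive, with a change of constants.

We note that if $|X+X|\ll|X|$ and a linear form $f$ has no zero on $X$, then
\begin{equation}\label{eq:popular}
f\text{ is constant, up to any fixed relative error, on $\gg|X|$ elements.}
\end{equation}
Otherwise no dyadic range of $|f|$ would contain $\gg|X|$ elements. Then the half of $X$ on which $|f|$ is smallest would have unboundedly many disjoint translates in $X+X$.

\begin{Lemma}\label{lem:bertini}
Let $E_0\subseteq E\subset\C^2$ be finite-dimensional $\Qb$-spaces such that $\dim E\le\dim E_0+1$ and $E_0$ spans $\C^2$. Then $E\cap\C x=\Qb x$ for all $x\in E_0$ outside the zero set of a non-zero form of degree less than $\dim E$.
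\end{Lemma}

\begin{proof}
The condition says that the $\Qb$-linear map $\det(x,\cdot):E\to\C$ has rank $\dim E-1$. This is the non-vanishing of a minor, so it suffices to find one such $x$.

The map $E\otimes\C\to\C^2$ is a complex point of a Grassmannian. Let $Z$ be the normalization of its closure over $\Qb$, with the tautological quotient bundle of rank two. The sections in $E_0$ span a space of rank two generically, and of rank at least one everywhere. By counting dimensions, a general $x\in E_0$ vanishes only in codimension at least two. If $\theta x\in E$, then $\theta$ is a rational function without poles on the projective variety $Z$, hence constant.
\end{proof}

\begin{Lemma}\label{lem:ratio}
Suppose that $m\to\infty$ distinct points of a complex projective space have two sets of lifts $X,X'$ which are close. Then for $\gg m$ points the quotient of the two lifts is one fixed algebraic number.
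\end{Lemma}

\begin{proof}
Suppose not. Discarding $o(m)$ points, we may assume that no fixed algebraic number occurs. Project generically to $\C^2$, and put $u=x_2/x_1$. By \eqref{eq:popular} and symmetry, we may assume that $x_1$ is within one percent of $1$ on $X$, and within one percent of a number of modulus at most $1$ on $X'$. The set $Q=X+X-X+X'-X'$ has size $O(m)$.

Fix $N$. Around each point take the smallest closed disc in the $u$-plane containing at least $N$ of the points, and halve its radius. By the Besicovitch theorem, at least $m/N$ of the halved discs have bounded overlap. So one of them, with centre $u_0=u(x_0)$, $x_0\in X$, and radius $r/2$, contains the images of only $O(N)$ elements of $Q$.

Let $X_1,X_1'$ be the lifts of $N$ points within $r$ of $u_0$. Split $X_1+X_1'$ into $O(1)$ sets on which $x_2-u_0x_1$ varies by at most $r/4$. If $w,w_0$ lie in one of them, then $x_0+w-w_0\in Q$ maps into the halved disc. Hence $|X_1+X_1'|\ll N$, with a constant independent of $N$.

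Apply Freiman's theorem to $X_1\cup X_1'$, and specify the coordinates along those sides which stay bounded as $N$ grows. For large $N$ we obtain $\gg N$ points whose lifts lie in $\alpha+G$ and $\beta+G$ respectively. Here $G\ni0$ is a grid of bounded rank and size $O(N)$, all of whose sides are as long as we wish. Apply Lemma~\ref{lem:bertini} to the $\Qb$-spans of $\{\alpha\}\cup G$ and $\{\alpha,\beta\}\cup G$. A non-zero polynomial of bounded degree vanishes on a small fraction of a box with long sides, so one of the quotients is algebraic.

The last step applies to all complex values of $\alpha$, $\beta$ and the generators for which the given pairs of lifts represent distinct points, and there are boundedly many possibilities for the integer coordinates. By (P6) one quotient lies in a fixed finite set, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:vanish}
Let $T$ be dense with an $s$-realization, where $s\le1$. Suppose that some solution vanishes exactly on $C$, or that $A$ and $B$ have similar sets of lifts. Then a large subset of $T$ belongs to $\cX_{s+1}$. The same holds with $B$ and $C$ exchanged.
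\end{Lemma}

\begin{proof}
In the second case, rescale so that the lifts are close, project from each $c\in C$ of degree $\gg n$, and apply Lemma~\ref{lem:ratio}. On a large subset $\lambda_a/\lambda_b$ is a constant $\theta$. The function with values $1,-\theta,0$ on $A,B,C$ is then a solution, and we are in the first case.

Let $f$ be the solution. If $s=0$, use $f$ and two generic linear forms as new coordinates. If $s=1$, use $f$, the form vanishing on $A$, and one generic form, omitting the triple inside the line of $A$ if there is one. This is a realization with one more collinear class.
\end{proof}

A set of $m$ points is \emph{spread} if every line contains $o(m)$ of them. A \emph{piece} is a pruned dense linear system whose three lifted classes are close, in which every class is spread or collinear, and in which either two classes are spread or the three lifted classes lie on parallel affine lines. Its \emph{good} classes are the spread ones in the first case, and all three in the second.

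Every dense linear system contains a large piece. To see this, apply Theorem~\ref{thm:tools}(a) and pass to collinear subsets whenever possible. If two classes become collinear, then by Ruzsa's covering lemma their lifts lie in $O(1)$ translates of the intersection of the two corresponding planes, and we choose one translate for each.

\begin{Lemma}\label{lem:unique}
Two sets of lifts with bounded doubling of a spread set of $m$ points are proportional on $\gg m$ points. If good classes of two pieces with $\asymp m$ points share $\gg m$ points, then their sets of lifts are similar.
\end{Lemma}

\begin{proof}
Write the lifts as $\tilde p$ and $\theta(p)\tilde p$. By Theorem~\ref{thm:tools}(b),(c), the second set contains $\gg m^2$ three-term progressions $(p_1,q,p_2)$. By Theorem~\ref{thm:ST}, lines with at least $R$ points account for $O(m^2/R)+o(m^2)$ pairs. So we may take the progressions on distinct lines. Modulo $\tilde q$ we have $\tilde p_2=-\theta(p_1)\tilde p_1/\theta(p_2)$. By Lemma~\ref{lem:ratio}, the quotient $\theta(p_1)/\theta(p_2)$ is constant for $\gg m^2$ pairs, and (P3) gives the first claim.

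For the second claim it remains to consider two pieces on concurrent lines. By Lemma~\ref{lem:tracks}(a) they have the same point of concurrency. Both sets of lifts of the common points then lie on parallel affine lines in one plane through the origin, so they are proportional.
\end{proof}

\begin{Lemma}\label{lem:gauge}
Let $|T|\ge\delta n^2$, and let the classes of $T$ be partitioned into parts. Suppose that $T$ is a disjoint union of pieces, with uniform constants, and that each class of a piece is a positive fraction of one part. Then some set of at least $\delta^2n^2/10$ triples has lifts for which all ratios lie in a fixed finite subset of $\Qb$. If there are only three parts, the set of lifts has bounded doubling.
\end{Lemma}

\begin{proof}
Fix a small $\eta$. Given a family of classes of pieces inside a part $X$, greedily choose disjoint sets $X_l$ of size at least $\eta|X|$, each contained in a member of the family, and give $X_l$ the lifts of that member. From every member discard the uncovered points, and the points of those $X_l$ which meet it in fewer than $\eta^2|X|$ points. This costs each piece a fraction $O(\eta)$ of its triples.

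Do this first for two good classes of each piece. The two corresponding points of the remaining triples form the edges of a graph. By Lemma~\ref{lem:unique}, the piece of an edge is similar to the sets $X_l$ containing its ends. By Cauchy--Schwarz, the neighbours of some vertex meet at least $\delta^2n^2/2$ edges. Keep these triples. Their pieces are all similar to one set, so after rescaling them we may assume that they are all close.

Now repeat the construction with all three classes of these pieces, and use the lifts of the new sets $X_l$. By Lemma~\ref{lem:ratio}, (P1) and (P2), outside a fraction $O(\eta)$ of each piece they differ from the lifts of that piece by factors in a fixed finite subset of $\Qb$. Both assertions follow.
\end{proof}

\begin{Lemma}\label{lem:blocks}
Let $T$ be wild. Suppose that its classes are partitioned so that any two of the parts met by a triple determine the third. Call the set of triples meeting three given parts a \emph{block}. Then either a large subset of $T$ uses at most one point of each part, or every large subset of $T$ meets a wild block. If the parts are the fibres of a homomorphism, the second alternative holds.
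\end{Lemma}

\begin{proof}
Suppose that the second alternative fails. By (P1) and (P5), a large set of triples lie in blocks with $\gg m^2$ triples and an additive subset of size $\gg m^2$, where $m$ is the total size of the three parts. If $m$ is bounded on a large subset, choose a random point from each part to get the first alternative.

Otherwise we may assume that $m\to\infty$, and apply Lemma~\ref{lem:shape} to every block in a complex realization of $T$. If a large set of triples is covered by pieces, then Lemma~\ref{lem:gauge} gives a large linear subset of $T$. If not, a large set is covered by pruned large subsets of blocks, each on a general cubic and with each class on one component. By Lemma~\ref{lem:tracks}(a), each part receives only $O(1)$ tracks. Choose one at random for each part. Lemma~\ref{lem:tracks}(b) then puts a large subset of $T$ on one cubic. Both conclusions contradict wildness.

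For the fibres of a homomorphism, the first alternative would give a large additive subset.
\end{proof}

\subsection{Valuations}

Valuations are written multiplicatively and may have any ordered value group. For their values, $\asymp$ means equality and $o(\cdot)$ means strict inequality. In affine coordinates $(u,x)$ with $u$ distinct on each triple, we identify a triple with the affine function $z(u)=\alpha+\beta u$ whose graph contains it.

\begin{Lemma}\label{lem:separate}
Let a wild system be realized over a valued field, or over a subfield of $\C$, in coordinates $(u,x)$ with $u$ injective. Then there are a wild subset and an affine substitution in $u$ after which $u_a,u_b,u_c$ have mutual chordal distances $\asymp1$ for every triple.
\end{Lemma}

\begin{proof}
Rename the classes so that $|u_b-u_c|$ is the smallest of the three distances on a large subset. For most of these triples the closed disc with this radius about $u_b$ contains $\gg n$ values $u_{c'}$. After translating $u$, it contains $0$ for a large subset. Exchanging $B$ and $C$ if necessary, we have $|u_b-u_c|\asymp|u_b|\ge|u_c|$. It now suffices to find a wild subset on which $|u_b|$ has constant order.

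If $|u_b|\asymp|u_c|$ or $|u_b|\asymp|u_a|$ on a large subset, use (P3). Otherwise we may assume that $|u_c|=o(|u_b|)$ and $|u_b|=o(|u_a|)$. The two longest sides of a triangle are comparable. So there are $\gg n^4$ choices of distinct $z,z',z''$ through a common $b$ whose slopes satisfy $d:=|\beta-\beta'|\asymp|\beta-\beta''|$. Specify the point $a_0$ of $z'$ and the point $c_0$ of $z''$ so that a large set of $z$ remains.

Subtract an affine function of $u$ from $x$ so that $x_{a_0}=x_{c_0}=0$. Then $|z(u_{a_0})|\asymp d|u_{a_0}|$ and $|z(u_{c_0})|\asymp d|u_b|$. Successively we get $|\beta|\asymp d$, $|x_c|\asymp d|u_b|$ and $|x_a|\asymp d|u_a|$. Thus
\[|x_c|\asymp|u_b|\,|x_a/u_a|.\]
This gives a homomorphism to the value group. In the archimedean case, rounding logarithms gives a homomorphism to $\Z$ on a large subset. By Lemma~\ref{lem:blocks} it has a wild block.
\end{proof}

The next lemma is a weighted form of Beck's theorem \cite{Bec}.

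\begin{Lemma}\label{lem:beck}
Map the points of a dense system to a projective plane of characteristic zero, not necessarily injectively. Suppose that each triple goes to three distinct collinear points, and that each line receives $o(n^2)$ triples. Then on a large subset, triples sent to the same line have the same image.
\end{Lemma}

\begin{proof}
Colouring the image randomly, we may assume that the classes have disjoint images. Let $n_\ell$ count the points mapped to a line $\ell$. By (P5) we may restrict to lines receiving at least $\eps n_\ell^2$ triples, for a fixed $\eps$, so that $n_\ell=o(n)$. Call a point \emph{light} on $\ell$ if its fibre has size at most $n_\ell/R$. If $\ell$ has at most $\eps n_\ell/2$ light points, then one image accounts for a fraction $1/(2R^3)$ of its triples. So it suffices to show that the other lines receive few triples when $R$ is large.

Let $l_t$ of them have $n_\ell\asymp2^t$, and let $w_i$ points have fibres of size $\asymp2^i$. Theorem~\ref{thm:ST}, summed over $2^i\ll2^t/R$, gives
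\[2^tl_t\ll l_t^{2/3}\sum_i2^{i/3}w_i^{2/3}+n+2^tl_t/R.\]
Hence $4^tl_t\ll\bigl(\sum_i2^{(i-t)/3}w_i^{2/3}\bigr)^3+2^tn$. By Young's inequality, $\sum_t4^tl_t\ll n^2/R+o(n^2)$.
\end{proof}

\begin{Lemma}\label{lem:reduce}
Let a wild system be realized over a valued field of residue characteristic zero. Suppose that all $u_p$ are integral, and that the residues $\bar u_a,\bar u_b,\bar u_c$ are distinct for each triple. Then after a substitution $x\mapsto(x-\alpha-\beta u)/\pi$, the reduction $(\bar u,\bar x)$ is a realization of a large subset.
\end{Lemma}

\begin{proof}
We may assume that the classes have disjoint sets of residues $\bar u$. Give the pairs $z=(\alpha,\beta)$ the maximum norm. It equals the maximum of $|z(u)|$ over any two values of $u$ from different classes. So (P5) applies to the triples in disjoint balls.

\emph{Step 1: there is no such wild system with $\bar u$ constant on each class.} Otherwise, by diagonalization, take one maximizing $\lim\sigma$, and prune it. Make the smallest closed ball containing its triples the unit ball. Constant multiples of $\bar x$ on the three classes form a homomorphism with at least two blocks. Let $f,g,h$ be its distributions on $A,B,C$.

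By Lemma~\ref{lem:blocks} and maximality, all but $o(n^2)$ triples lie in blocks with $\sigma\le\sigma(T)+o(1)$. Therefore $\sum_{i+j+l=0}(f_ig_jh_l)^{2/3}\to1$. By H\"older's inequality, the probability measures $f_ig_j$, $g_jh_l$ and $h_lf_i$ on $\{i+j+l=0\}$ differ by $o(1)$ in total variation. Taking Fourier transforms, each of $|\hat f|,|\hat g|,|\hat h|$ is uniformly within $o(1)$ of the product of the other two. At each character they are thus all near $0$ or all near $1$.

The dual of a finitely generated torsion-free group is connected, so they are always near $1$. By Parseval's identity, the three parts of one block contain all but $o(n)$ points. Any other point has degree $o(n)$, which is a contradiction.

\emph{Step 2: some closed ball contains a large subset with only $o(n^2)$ triples in each open ball of the same radius.} Suppose not, and fix $\eps>0$. Call a ball heavy if it contains at least $\eps n^2$ triples, and choose a triple $z_i$ in each of the boundedly many minimal heavy closed balls. The smallest heavy closed ball $D(z)$ containing $z$ is one of these, or has centre $z_i$ and radius $|z-z_i|$ for some $i$. That radius equals $|x_p-z_i(u_p)|$ for two points $p$ of $z$. By (P2) and (P3), $D(z)$ takes boundedly many values outside a set of $\eps n^2$ triples.

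The open balls about the triples $z$ with the radii of the $D(z)$ are disjoint or equal, and none is heavy. By our supposition, boundedly many of them cover all but $2\eps n^2$ triples. Keep only these triples. If a point occurs in two of the balls, its residue $\bar u$ is determined by them, because $(z-z')(u_p)=0$.

Now consider points occurring in only one ball. Those of degree less than $\gamma n$ lie in at most $\gamma n^2$ triples. The others occur in balls using at least $\gamma n$ points from each of two classes. There are at most $\gamma^{-2}$ such balls, containing at most $\gamma^{-2}\eps n^2$ triples. Choose $\gamma$ and then $\eps$ small. We obtain a large subset on which $\bar u$ takes boundedly many values, contrary to Step 1.

Make the ball of Step 2 the unit ball, and apply Lemma~\ref{lem:beck} to $(\bar u,\bar x)$. The fibres define blocks, none of which is wild by Step 1. Lemma~\ref{lem:blocks} gives a large subset on which the reduction is injective.
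\end{proof}

\emph{From now on $s\in\{0,1\}$, and we assume that $\cX_{s+1}$ has no wild member.}

\begin{Proposition}\label{prop:balanced}
Let a wild system have an $s$-realization over a valued field of residue characteristic zero. Then every solution is unbalanced on only $o(n^2)$ triples.
\end{Proposition}

\begin{proof}
Otherwise we may assume that $|\lambda_bf(b)|<|\lambda_cf(c)|$ for all triples. Let $f_0,f_1,f_2$ be homogeneous coordinates, with $f_0$ nowhere zero and with $f_1=0$ on $A$ if $s=1$. Adjoin a transcendental $\tau$ smaller than all non-zero elements of the field. Then $(f+\tau f_0,f_1,f_2)$ is again an $s$-realization, and its first coordinate satisfies the same strict inequality. So we may use affine coordinates with $f=1$ and $u$ injective. The inequality becomes $|u_a-u_c|<|u_a-u_b|$.

After Lemma~\ref{lem:separate}, the three values of $u$ have distinct reductions in $\PP^1$, and the inequality forces $\bar u_b=\infty$. Make all $u_p$ integral by a projective change of coordinates that is invertible on the residues of $u$, and apply Lemma~\ref{lem:reduce}. In the reduction $B$ is collinear, and so is $A$ if $s=1$. This gives a wild member of $\cX_{s+1}$.
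\end{proof}

\subsection{A distance between triples}\label{sec:distance}

Suppose, for a contradiction, that $\cX_s$ has a wild member. By Lemma~\ref{lem:separate}, the pigeonhole principle and a projective transformation, there is one with a complex $s$-realization in which $u(A),u(B),u(C)$ lie within $1/20$ of $0,1,-1$ respectively. Call a class \emph{small} if it has a set of lifts with bounded doubling. Among the wild subsets, of any size, choose $T$ with as many small classes as possible. Below we replace $T$ by large subsets without changing its name.

By \eqref{eq:popular} we may assume that on the lifts $X$ of a small class both $u$ and its denominator are nearly constant. For counting purposes we add to this class the $O(n)$ points represented by $X+X-X$, with multiplicity. All values of $u$ remain within $1/10$ of $0,1,-1$.

Put $\|z\|=\sup_{|u|\le2}|z(u)|$. Let $N_A(z,r)$ count the $a\in A$ with $|x_a-z(u_a)|\le r$, define $N_B,N_C$ likewise, and let $N$ be their sum.

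\begin{Lemma}\label{lem:doubling}
For a large set of triples $z$, all $r>0$ and each class $X$, we have $N_X(z,r)\gg N(z,2r)$.
\end{Lemma}

\begin{proof}
Call $z\in T'$ \emph{typical in $T'$} if the following holds for every $p\in z$, every class $X$ not containing $p$, and every $r$: at least $\eps N_X(z,r)$ triples of $T'$ through $p$ have slope within $2r$ of the slope of $z$. For each $q$ counted by $N_X(z,r)$, the line $pq$ has such a slope. Apply the Besicovitch theorem to the slopes of the lines $pq$, $q\in X$. It shows that all but $O(\eps n^2)$ triples of $T'$ are typical. Let $T^1$ be the set of triples typical in $T$, and let $z=(a,b,c)$ be typical in $T^1$.

Put $m=N_B(z,2r)$. There are $\gg m$ triples of $T^1$ through $a$ with slopes within $4r$ of that of $z$ and within $r/100$ of each other. Let $z'$ be one of them. Then $N_C(z',3r/100)\gg m$. Typicality at the $B$-point of $z'$ gives $N_A(z',r/5)\gg m$. Since $|z-z'|\le4r/5$ on $u(A)$, we obtain $N_A(z,r)\gg N_B(z,2r)$. The same holds for any two distinct classes, and the lemma follows.
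\end{proof}

Restrict $T$ to these triples, keeping the functions $N$. Put $\rho(z,z)=0$, and otherwise $\rho(z,z')=\max(N(z,r),N(z',r))$, where $r=\|z-z'\|$. From now on a \emph{ball} is a set $\cB(z,M)=\{z'\in T:\rho(z,z')\le M\}$. For a fixed $L\ge2$ we have:

(R1) $\rho(z,z'')\le L\max(\rho(z,z'),\rho(z',z''))$.

(R2) A ball of radius $M\ge1$ involves at most $LM$ points. The lifts of its points in a small class have $O(M)$ pairwise sums.

(R3) If $1\le M'\le M$, then a ball of radius $M$ contains at most $L(M/M')^2$ triples with mutual distances greater than $M'$.

(R4) Let $z_1,z_2,\ldots$ pass through one point and lie in a ball of radius $M$. If $M\ge m_1\ge m_2\ge\cdots$ and $\rho(z_i,z_l)>m_i$ for $i<l$, then $\sum m_i\le LM$.

The first two properties follow at once from Lemma~\ref{lem:doubling} and $N(z',r)\le N(z,r+\|z-z'\|)$. For the other two, let $r_i=\min_{l\ne i}\|z_i-z_l\|$. Each class has $\gg M'$, respectively $\gg m_i$, points counted by $N(z_i,r_i/100)$, and only $O(M)$ points are counted altogether. In (R3), no pair from $A\times B$ is counted for two indices. In (R4), no point outside the class of the common point is counted twice.

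Put $M_j=L^{2j}$. We may assume further that
\begin{equation}\label{eq:nocubic}
\text{a general cubic carries $o(M^2)$ triples of a ball of radius $M\to\infty$.}
\end{equation}
Indeed, let $E_j$ consist of the $z$ lying on a general cubic that carries at least $M_j^{2-1/40}$ triples of $\cB(z,M_j)$. Cover $T$ by $O(n^2/M_j^2)$ balls $\cB(z_0,M_j)$. If $z\in E_j\setminus E_{j+1}$ lies in one of them, its cubic carries $\asymp M_j^{2-1/40}$ triples of $\cB(z_0,LM_j)$. So Lemma~\ref{lem:tracks}(c) gives $|E_j\setminus E_{j+1}|\ll n^2M_j^{-1/160}$. At the first level $J$ at which every ball equals $T$, the same lemma, summed dyadically, gives $|E_J|=o(n^2)$, because $T$ is wild. Now delete the sets $E_j$ with $j_*\le j\le J$, for a large fixed $j_*$.

The \emph{graph} of a set of triples has an edge $bc$ for each triple. A function \emph{cuts} a triple if it takes different values at $b$ and $c$.

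\begin{Lemma}\label{lem:forest}
Let $T'$ be a subset of a ball of radius $M_J$ with $|T'|\ge\delta M_J^2$. The following hold with constants, including $\gamma>0$, that depend only on $\delta$ and $L$.
\begin{enumerate}
\item[(a)] There are sets $T_0\subseteq\dots\subseteq T_J\subseteq T'$ with $|T_0|\ge|T'|/2$ such that, for $z\in T_j$ and $p\in z$, at least $\gamma M_j$ triples of $T_j\cap\cB(z,M_j)$ contain $p$.
\item[(b)] For each $j\le J$ there is a family of \emph{nodes} $\nu=(W_\nu,Y_\nu)$ of level $j$. Here $W_\nu\subseteq T'$ lies in a ball of radius $M_{j+1}$ and has a connected graph, $Y_\nu$ is a set of $\asymp M_j$ of its vertices, and each $X\subseteq Y_\nu$ sends $\gg|X||Y_\nu\setminus X|$ edges to $Y_\nu\setminus X$. A ball of radius $M\ge M_j$ meets $O(M^2/M_j^2)$ nodes of level $j$, and $\cB(z,M_{j+2})$ contains one for each $z\in T_0$.
\item[(c)] Each node $\nu$ of level $j<J$ has a \emph{parent} $\nu'$ of level $j+1$ with $W_\nu\subseteq W_{\nu'}$ and $|Y_\nu\cap Y_{\nu'}|\gg M_j$.
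\item[(d)] A function cutting at most $\eps M_j^2$ triples of $W_\nu$ has a constant \emph{majority value} on all but $O(\eps M_j)$ points of $Y_\nu$. If this hypothesis holds for a node and its parent, and $\eps$ is small, then the two values agree.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $j=J,J-1,\dots,0$, as long as a pair $(z,p)$ violates (a), delete the fewer than $\gamma M_j$ triples in question. Call the remainder $T_j$. By (R2) and (R4), at most $\gamma L^2M_J^2$ triples are deleted in total. This proves (a).

Choose a maximal subset of $T_j$ with mutual distances greater than $M_j$. For each member $z$ consider the graph of the \emph{window} $T_j\cap\cB(z,M_{j+1})$. Repeatedly split a set of vertices into two sets $X,X'$ whenever fewer than $\eta|X||X'|$ edges join them. In the end $O(\eta M_j^2)$ edges join different sets. The sets with at least $\max(2,\gamma M_j/2)$ vertices are the $Y_\nu$, and $W_\nu$ is the component of the window containing $Y_\nu$. Only $O(\eta M_j/\gamma)$ vertices of degree at least $\gamma M_j$ lie outside the $Y_\nu$.

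By (a), each window has at least $\gamma M_j$ vertices of such degree. By (R1) and (a), each window is also contained in a window of the next level in which all its vertices have degree at least $\gamma M_{j+1}$. For small $\eta$ this gives (b) and (c), using (R3) for the number of nodes. Part (d) follows by summing the inequality in (b) over the level sets of the function, and then using (c).
\end{proof}

\subsection{Propagation over a number field}

Fix a number field $k$ and a finite set $S$ of primes. Call a valuation of $\C$, possibly trivial, \emph{admissible} if its residue characteristic is not in $S$. Suppose that a subset of $T$ is placed in $\PP^{D-1}(\C)$, with distinct points and with collinear triples on distinct lines.

An \emph{$\eps$-cell of level $j$} is a subset $W$ of a ball of radius $M_j$, together with lifts of its points, such that:

(C1) The lifts span $\C^D$, they lie in $k^D$ for a suitable basis depending on $W$, and the ratios are $S$-units.

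(C2) For every admissible valuation and every linear form $f$, the number $|f(\tilde p)|$ equals its maximum $m_W(f)$ over $W$ at all but $\eps M_j$ vertices of the graph of $W$.

(C3) All but $\eps M_j$ of the lifts are, at every admissible valuation, primitive in the lattice generated by the lifts.

\begin{Proposition}\label{prop:cells}
Let $\eps$ be small in terms of $\delta,D,L$ only. Let $T'$ be a union of $\eps$-cells of levels at most $J$, inside a ball of radius $M_J\to\infty$, with $|T'|\ge\delta M_J^2$. Suppose that each cell of level $j$ has at least $\delta M_j^2$ triples and is at distance greater than $M_{j+2}$ from all other cells. Then $T'$ is not wild.
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lem:forest} to $T'$. A cell meeting $T_0$ contains a node of its own level. There are $O(1)$ nodes of level $J$, so a large part of $T'$ consists of cells whose nodes have a common ancestor. Call these cells chosen.

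An ancestor of level $j$ of such a node meets only cells of level at most $j$, by the separation hypothesis. These contain $O(M_j^2)$ triples in total. Hence, if a function is constant on each cell outside a fraction $O(\eps)$ of its vertices, then Lemma~\ref{lem:forest}(d) shows that it has the same majority value on all chosen cells.

Each cell $W$ lies in a copy $\Sigma_W$ of $\PP^{D-1}(k)$. By (C2) for the trivial valuation, a hyperplane contains at most $\eps M_j$ of its vertices. So any set of more than $D\eps M_j$ vertices contains a projective frame, which determines $\Sigma_W$. The preceding paragraph therefore applies to the indicator function of any $\Sigma_W$, and all chosen cells have the same $\Sigma_W$. Rescaling each cell, we place all their lifts in one space $k^D$.

Next apply the same paragraph to $|f/f_0|$, where $f_0$ is a linear form with no zero on our points. It shows that the norms $m_W$ of the chosen cells are proportional. So their lattices are homothetic at every admissible valuation. Enlarge $S$ so that the $S$-integers of $k$ form a principal ideal domain, and choose new lifts that are primitive in the lattice of one cell. By (C1) and (C3), the ratios are $S$-units on a large subset.

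Suppose that this subset is wild. Project it generically to a plane over $k$, and apply Lemma~\ref{lem:separate} successively at the archimedean places and the places above $S$. At such a place $v$ write $u=f/g$, and put $w_v(p)=\max(|f(\tilde p)|_v,|g(\tilde p)|_v)$. The coefficients of a triple are the $2\times2$ minors of the values of $f,g$. So on the resulting wild subset
\[|\lambda_a|_vw_v(a)\asymp|\lambda_b|_vw_v(b)\asymp|\lambda_c|_vw_v(c).\]
By Dirichlet's unit theorem we can multiply each lift by an $S$-unit so that the order of $w_v(p)$ does not depend on $v$. The product formula then shows that the ratios have size $\asymp1$ at all these places. They take boundedly many values, contradicting wildness.
\end{proof}

\subsection{Small scales}\label{sec:small}

\begin{Proposition}\label{prop:small}
Every large subset $T'$ of $T$ contains an additive set of $\gg M^2$ triples inside a ball of radius $M$, for some $M\to\infty$.
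\end{Proposition}

\begin{proof}
Suppose not. Then any $\gg M^2$ triples of $T'$ in a ball of radius $M\to\infty$ form a wild system.

\emph{Step 1: in such a ball, only $o(M^2)$ triples of $T'$ have $b$ or $c$ on a given curve of bounded degree $d$.} Suppose that $\gg M^2$ triples have $b$ on the curve $G(u,x)=0$, and apply Lemma~\ref{lem:forest}(a) to them. Fix a level $j$ and a large $R$. For $a\in A$ write
\[G(u,x_a+\beta(u-u_a))=\sum_iG_i(\beta)u^i.\]
For $z$ through $a$, let $\Delta$ be the distance from its slope to the nearest root of a non-zero $G_i$. Call $z$ exceptional if some triple of $\cB(z,M_j)$ through $a$ differs from it in slope by at least $\Delta/R$. If so, and $\Delta>0$, then $N(z,8\Delta)\ll_RM_j$ by Lemma~\ref{lem:doubling}. Taking the largest $\Delta$ belonging to each root, we see that $a$ lies in $O_{R,j}(1)$ exceptional triples. So some $z\in T_j$ is not exceptional.

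For the $\gamma M_j$ nearby triples through $a$, the coefficients $G_i$ change by factors $1+O(1/R)$. Hence $\gg M_j$ of their points $b$ have $u_b$ within $O(R^{-1/d})$ of one number $u_0$. These points lie in $\gg M_j^2$ triples of $\cB(z,M_{j+1})$, on which $f=u-u_0$ satisfies $|\lambda_bf(b)|\ll R^{-1/d}|\lambda_cf(c)|$.

Let $R\to\infty$ with $j$ fixed. One abstract system occurs infinitely often. We obtain an $s$-realization of it over an ultrapower of $\C$, valued by its ring of bounded elements, with a solution unbalanced on every triple. Letting $j\to\infty$ contradicts Proposition~\ref{prop:balanced}.

\emph{Step 2: spaces of solutions.} Apply Lemma~\ref{lem:forest} to $T'$. Consider any $s$-realization of a node of level $j$, with lifts $(1,u,x)$, and any valuation $v$ of residue characteristic zero. If $f$ is a solution, then $|f|_v$ cuts only triples on which $f$ or $1$ is unbalanced. By Proposition~\ref{prop:balanced} and (P1), there are at most $\eps_jM_j^2$ of these, where $\eps_j\to0$ as $j\to\infty$.

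Above a fixed level $j_0$, the function $|f|_v$ therefore has a majority value $\|f\|_v$, which is the same for a node and its parent. It is an ultrametric seminorm whose null space does not depend on $v$. Let $V_\nu$ be the space of solutions on $W_\nu$ modulo this null space. Considering a generic element, we see that the null space vanishes on a set $Y'_\nu$ containing all but $O(\eps_jM_j)$ points of $Y_\nu$. Restriction from a node to a descendant gives an injective isometry of these spaces.

Choose a spanning tree of the point--triple incidence graph of $W_\nu$. Rescale lifts and relations so that the coefficients on its edges are $1$. We call $\nu$ \emph{algebraic} if all these normalized coefficients are algebraic numbers.

\emph{Step 3: finding algebraic nodes.} Fix $j_1\ge j_0$. Let $\omega$ be a node of level $j\to\infty$, put $M=M_j$, and let $\cF$ be a family of $\gg M^2$ descendants of level $j_1$ with disjoint sets $W_\nu$. Take any complex $s$-realization of $W_\omega$ which satisfies the conclusion of Step 1 and for which all the maps $V_\omega\to V_\nu$ are onto. We claim that some $\nu\in\cF$ is algebraic.

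Suppose not. Work over the field generated over $\Qb$ by the coordinates. It has a family of discrete absolute values $v$ with a product formula, for which only the elements of $\Qb^*$ are units everywhere \cite[\S1.4]{BomGub}. Put $V=V_\omega$. Its dimension is bounded, and is at least $3$ by Step 1. Each $\|f\|_v$ is attained on a subset of $Y'_\nu$ whose evaluations span $V^*$. So the unit balls are lattices, and for almost all $v$ they are generated by one basis. We use the induced norms on dual spaces, tensor powers and exterior powers.

For given $f$ and $v$, all but $o(M^2)$ of the $W_\nu$ contain no triple cut by $|f|_v$, and then $|f|_v=\|f\|_v$ at all their vertices. Apply this to a generic null solution and discard the exceptions. Every point $p$ of every $W_\nu$ now defines a non-zero functional $\hat p\in V^*$. Put
\[\delta_v(p,q)=\log\frac{\|\hat p\|_v\|\hat q\|_v}{\|\hat p\wedge\hat q\|_v}\ge0,\qquad \eta_\nu=\max\sum_v\delta_v(p,q),\]
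where the maximum is over pairs in a triple of $W_\nu$. For each triple,
\[\log\frac{|\lambda_a|_v\|\hat a\|_v}{|\lambda_b|_v\|\hat b\|_v}=\delta_v(a,c)-\delta_v(b,c).\]
Let $p'$ be the multiple of $\hat p$ given by the normalization of $\nu$. Following paths in the tree, we get $\sum_v\bigl|\log(\|p'\|_v/\|q'\|_v)\bigr|\ll\eta_\nu$ for all points $p,q$ of $W_\nu$. It follows that the normalized coefficients have height $O(\eta_\nu)$. In particular $\eta_\nu>0$.

By surjectivity and Cramer's rule, $V$ has a basis $f_i$ such that the values $f_i(p')$, $p\in Y'_\nu$, have height $O(\eta_\nu)$. A generic constant combination of an orthonormal basis shows that $\|\hat p\|_v=1$ on most of $Y_\nu$. Hence $\|f_i\|_v\le\max_{p\in Y'_\nu}|f_i(p')|_v/\|p'\|_v$. Among the bases obtained from the various $\nu$, choose one minimizing $\mu=\sum_v\log\max_i\|f_i\|_v$. For non-zero $\xi\in\bigwedge^rV^*$ put $h(\xi)=r\mu+\sum_v\log\|\xi\|_v$. The product formula gives $h\ge0$. We conclude that
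\[h(\hat p)\ll\eta_\nu\ \text{ for all points $p$ of }W_\nu,\qquad \sum_v\delta_v(p,q)\le h(\hat p)+h(\hat q).\]
So the largest height $h_\nu$ of a point of $W_\nu$ satisfies $h_\nu\asymp\eta_\nu$.

If $\{p,q_1,q_2\}$ and $\{p,q_3,q_4\}$ are distinct triples, then $h(\hat p)\le\sum_ih(\hat q_i)$. This follows from the inequality
\[\|\hat p\|_v\|\hat p\wedge\hat q_1\wedge\hat q_3\|_v\le\|\hat p\wedge\hat q_1\|_v\|\hat p\wedge\hat q_3\|_v,\]
because $\hat p\wedge\hat q_1$ is proportional to $\hat q_1\wedge\hat q_2$, and similarly for $q_3,q_4$. Thus for all but $O(M)$ nodes some triple has two points with heights in $[h_\nu/4,h_\nu]$. By (P3) we may assume that all $\eta_\nu$ are comparable to one number $\eta$. For each $\nu$ take a pair $(p,q)$ attaining $\eta_\nu$, with $p\in B\cup C$. Pruning these pairs gives a bipartite graph $H$ with $\asymp M$ vertices and all degrees $\gg M$.

For each $v$, only $o(M)$ of the vertices $q$ have a given reduction in $\PP(V^*)$. To see this, apply the remark on uncut triples to an orthonormal basis and one further element of norm one. It shows that a given hyperplane over the residue field contains a reduced point of $B\cup C$ for only $o(M^2)$ nodes. This settles the case $q\in B\cup C$. If $\gg M^2$ nodes had a triple with a given reduced $A$-point, then projection from that point would identify the reductions of $b$ and $c$. By (P3), these would lie on one line for $\gg M^2$ nodes, which is impossible since $\dim V\ge3$.

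Fix a large $m$, and choose vertices $q_1,\dots,q_m$ independently at random. Let $\Sigma(p)=\sum_v\max_i\delta_v(p,q_i)$, with the maximum taken over the $q_i$ adjacent to $p$ in $H$. Given $p$ and $v$, each $q_i$ has $\delta_v(p,q_i)>0$ with probability $o(1)$. Hence $\mathbb E\,\Sigma(p)\gg m\eta$, while always $\Sigma(p)\ll m\eta$. So for some choice, $\gg M$ vertices $p$ have $\Sigma(p)\gg m\eta$, with constants independent of $m$.

Let $d=\lceil2\sqrt m\,\rceil$. Any $2m$ points lie on a plane curve of degree $d$, and such a curve contains only $o(M)$ vertices $p$. We can therefore choose $p_1,\dots,p_m$ with $\Sigma(p_l)\gg m\eta$ so that the tensors $\hat p_l^{\otimes d}$ are independent modulo the span of the $\hat q_i^{\otimes d}$. Let $\xi$ be their exterior product with a basis of that span chosen among the $\hat q_i^{\otimes d}$. At each $v$ we may subtract from $\hat p_l^{\otimes d}$ a multiple of the nearest $\hat q_i^{\otimes d}$, gaining a factor $\exp(-\delta_v(p_l,q_i))$. The product formula, applied to a non-zero coordinate of $\xi$, gives
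\[m^2\eta\ll\sum_l\Sigma(p_l)\le d\sum_lh(\hat p_l)+d\sum_ih(\hat q_i)\ll m^{3/2}\eta.\]
This is false for large $m$, and the claim follows.

\emph{Step 4: conclusion.} Return to the given realization. Along the chain of ancestors of a node of level $j_0$, the dimension of $V_\nu$ is non-increasing and bounded by a fixed $D_0$. Its average over these chains has a limit for each fixed level, and these limits converge as the level grows. So for every large fixed $j_1$ there is $j_3\to\infty$ such that the dimension is constant from level $j_1$ to level $j_3$ along half of the chains. By Lemma~\ref{lem:forest}(b), these chains contain a family $\mathcal G$ of $\gg(n/M_{j_1})^2$ nodes of level $j_1$ with mutual distances greater than $M_{j_1+3}$. The constant does not depend on $j_1$.

Fix a small $\eps'>0$. By (P1), Step 3 holds for all families of at least $\eps'(M_{j_2}/M_{j_1})^2$ descendants of a node of a sufficiently large fixed level $j_2$, with Step 1 required only for one fixed degree and one fixed error. There are finitely many possibilities for the combinatorial data, and the hypotheses on the realization are constructible over $\Q$. By (P6), every such family has a member whose normalized coefficients lie in a fixed finite set $\Xi\subset\Qb$. If $\eps'$ is small enough, half of $\mathcal G$ therefore has this property. Some node $\omega$ of level $j_3$ has $\gg(M_{j_3}/M_{j_1})^2$ of these as descendants.

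For each of them take the triples with $b,c\in Y'_\nu$, placed in $\PP(V_\omega^*)$ with their normalized lifts. Since $V_\omega=V_\nu$, the coordinates of these lifts, in a basis chosen among them, lie in a fixed finite subset of $k=\Q(\Xi)$. Choose $S$ so that the ratios and all non-zero minors of these coordinates are $S$-units. Then (C1) and (C3) hold. Every basis among the lifts generates their lattice at each admissible valuation. So the points where $|f|$ is not maximal lie in a hyperplane, and there are $O(\eps_{j_1}M_{j_1})$ such vertices. This gives (C2). For large $j_1$, Proposition~\ref{prop:cells} contradicts our supposition.
\end{proof}

\subsection{The last additive scale}

Choose $J$ with $M_J\asymp n$ such that $T$ lies in a ball of radius $M_J$, and let $T_j$ and $\gamma$ be given by Lemma~\ref{lem:forest}(a) for $T$. For a fixed $\kappa>0$, let $j(z)$ be the largest $j\le J$ such that $T_j\cap\cB(z,M_{j+2})$ has an additive subset of size at least $\kappa M_j^2$. As $T$ is wild, $J-j(z)\to\infty$.

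For all small $\kappa$ we also have $j(z)\to\infty$, uniformly on at least half of $T_0$. To see this, let $T'\subseteq T_0$ be large. Let $Z(q,R)$ be the union of the additive subsets of $T'$ that lie in a ball of some radius $M\ge R$ and have size at least $M^2/q$. If $Z(q,R)$ were never large for $q$ fixed and $R\to\infty$, we could choose fixed $R_q$ with $|Z(q,R_q)|\le4^{-q}|T'|$. Deleting these sets, for $q$ up to a slowly growing bound, would contradict Proposition~\ref{prop:small}. So some such $Z(q,R)$ is large, and the assertion follows from (P2).

\begin{Proposition}\label{prop:last}
Fix $\eps>0$, and let $\kappa$ be fixed and sufficiently small. If $j=j(z)\to\infty$, then $\cB(z,M_{j+3})$ contains an $\eps$-cell of level $j+3$ in the given plane, for some fixed $k$ and $S$. It has at least $\delta'M_{j+3}^2$ triples, where $\delta'>0$ depends only on $\gamma$ and $L$.
\end{Proposition}

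\begin{proof}
Put $M=M_{j+1}$ and $\cB=T_{j+1}\cap\cB(z,M_{j+3})$. By the definition of $j$, the set $\cB$ has no additive subset of size $\kappa M^2$. We write $\gg_\gamma$ when the constant depends only on $\gamma$ and $L$.

\emph{Step 1: expanding pieces.} By Lemma~\ref{lem:shape} and \eqref{eq:nocubic}, every large additive subset of $\cB$ contains a large piece $U$. Call a class $X$ of $U$ \emph{expandable} if no large subset of $\cB$ whose triples all meet $X$ is wild. We claim that $U$ can be chosen with two expandable classes.

Let $s=1$, and let $g$ be the linear form vanishing on $A$. By (P3) we may assume that $g$ is a non-zero constant on each of the lifted classes $B,C$ of $U$. Take a pruned large subset of $\cB$ whose $B$-points belong to $U$, and a point $c_0$ of it. Its $\gg M$ neighbours in $A$ have lifts $\tilde b-\tilde c_0$, where $g(\tilde c_0)=g(\tilde b)$. These lifts are close to the lifted class $B$ of $U$. By Lemma~\ref{lem:vanish}, the triples through these neighbours do not form a wild system. So $B$ is expandable, and so is $C$.

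Let $s=0$. A collinear class of $U$ is expandable because $\cX_1$ has no wild member. A class of $U$ lying in a class of $T$ which is not small is expandable by (R2) and the maximal choice of $T$. The only remaining case is that two spread classes of $U$ lie in small classes of $T$. By Lemma~\ref{lem:unique} and (R2), these two classes of $\cB$ then have similar sets of lifts. Lemma~\ref{lem:vanish} shows that every class is expandable.

\emph{Step 2: a dense set with algebraic ratios.} Start with such a piece in $T_j\cap\cB(z,M_{j+2})$. Through each point of an expandable class, take the $\gamma M$ nearby triples of $T_{j+1}$ given by Lemma~\ref{lem:forest}(a). By (P2), boundedly many pieces, each with two expandable classes, cover half of them. One of our points lies in at least $\gamma M/2$ covered triples. So at least $\gamma M/2$ points belong to expandable classes of these pieces.

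Repeat the operation with those points. By (R1) we stay inside $\cB$, and we obtain $\gg_\gamma M^2$ triples covered by boundedly many pieces. Lemma~\ref{lem:gauge} gives $\gg_\gamma M^2$ triples with a set $X$ of lifts of bounded doubling and with ratios in a fixed finite subset of $\Qb$.

Discard the patterns of ratios occurring $o(M^2)$ times, and let $k$ be the field generated by the remaining ratios. By the Pl\"unnecke--Ruzsa inequalities, the fixed numbers $\theta$ with $|X+\theta X|\ll M$ form a field. By Theorem~\ref{thm:tools}(a) this field contains $k$.

Among the subsets of these triples choose $W$ maximizing $|W|\,|A_W|^{-1/2}|Y|^{-5/4}$, where $A_W$ is its first class and $Y$ is the union of the other two. Since $|W|\le\min(|A_W||Y|,|Y|^2)$, we have $|W|\gg_\gamma M^2$. Maximality also shows that all degrees are $\gg_\gamma M$, and that each $Y_1\subseteq Y$ sends $\gg_\gamma|Y_1||Y\setminus Y_1|$ edges to its complement. We show that $W$ is a cell.

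\emph{Step 3: condition (C2) holds for every solution $f$.} Choose $S$ so that the ratios are $S$-units, and so that $\chi-1$ is zero or an $S$-unit for each product $\chi$ of four ratios. Suppose that $|f(b)|<|f(c)|$ for $\eps_1M^2$ triples, at an admissible valuation. For these triples $\lambda_af(a)/(\lambda_cf(c))$ has residue $-1$. Around every four-cycle of their pairs $ac$, the alternating product of the $\lambda_a/\lambda_c$ has residue $1$, and hence equals $1$.

Some edge $a_0c_0$ lies in $\gg_{\gamma,\eps_1}M^2$ four-cycles. On the opposite edges, $\lambda_a/\lambda_c$ is a function of $a$ times a function of $c$. These triples therefore have a solution vanishing exactly on $B$. By Lemma~\ref{lem:vanish} and (P1), they contain an additive set of size $\gg_{\gamma,\eps_1}M^2$, which is impossible for small $\kappa$. The same argument applies with $B$ and $C$ exchanged. Hence $|f|$ has one value on all but $O_\gamma(\eps_1M)$ points of $Y$.

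If a point had a greater value, each triple through it would contain a second such point. Using the degree bound twice, we would find $\gg_\gamma M^2$ triples with such a point in $Y$. For small $\eps_1$ this is impossible, and (C2) follows.

\emph{Step 4: every solution on $W$ is a linear form.} Otherwise a further solution places $W$ in $\PP^3$. By Step 3, each plane contains $O_\gamma(\eps_1M)$ points of $Y$. By Theorem~\ref{thm:tools}(a) and (P2), cover almost all of $W$ by boundedly many large sets with constant ratios, whose lifted classes in $\C^4$ are similar. Colour the points by the similarity class of a set containing them. This is unambiguous outside $o(M)$ points and cuts few triples, so one colour occupies almost all of $Y$.

By Freiman's theorem, the lifts of that colour lie in boundedly many dilates of translates of a grid of size $O(M)$ with an unbounded side. Project from the point represented by the generator of that side. For at least half of the triples, the points $b,c$ lie in a set with only $o(M)$ images.

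Suppose that this happens for arbitrarily small $\kappa$. Then we may let $\eps_1\to0$, and diagonalization gives a wild system in $\PP^3$ with $o(M^2)$ triples in each plane and with a projection under which $B$ has $o(M)$ images. Discard the $O(M)$ triples whose lines contain the centre, and apply Lemma~\ref{lem:beck}. Each block lies on three concurrent coplanar lines, so none is wild. But no large subset uses only one point of each fibre. This contradicts Lemma~\ref{lem:blocks}.

The space of solutions is defined over $k$, so we may now take the lifts in $k^3$. This proves (C1).

\emph{Step 5: condition (C3).} Let $\omega_1,\dots,\omega_d$ be an integral basis of $k$, and scale the boundedly many relations to have integral coefficients $\lambda$. By Step 2, the vectors $\omega_i\tilde p$ and $\lambda\omega_i\tilde p$ form a set with bounded doubling. Theorem~\ref{thm:tools}(b) gives them coordinates $y$ in a box $Q\subset\Z^e$ of size $O(M)$, with $\pi\circ y$ the identity, such that $y$ respects all integer relations of a given bounded size.

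Define $\Q$-linear maps $y_p:k\to\Q^e$ by $y_p(\omega_i)=y(\omega_i\tilde p)$. Then $y_a(\lambda_a\omega)+y_b(\lambda_b\omega)+y_c(\lambda_c\omega)=0$ for all triples and all $\omega\in k$. Each coordinate of $y_p$ thus has the form $\omega\mapsto\operatorname{Tr}(\omega f(p))$ for a solution $f$. By Step 4 there is a $\Q$-linear map $\Phi:k^3\to\Q^e$ with $\Phi(\omega_i\tilde p)=y(\omega_i\tilde p)$. It is injective, since $\pi\circ\Phi$ is the identity. It maps the $\mathcal O_k$-lattice $\Lambda$ generated by the lifts into $\Z^e$.

Suppose that $\tilde p\in\mathfrak p\Lambda$ for a prime ideal $\mathfrak p$. There are $N\mathfrak p-1$ non-zero elements $\theta=\sum t_i\omega_i$ of $\mathfrak p^{-1}$ with $0\le t_i<1$. For each of them, $\Phi(\theta\tilde p)$ is an integer point in the $d$-fold dilate of $Q$. Distinct points $p$ give distinct integer points, and there are only $O(M)$ of these. So if $S$ contains all primes up to a large fixed bound, at most $\eps M$ lifts violate (C3).
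\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Among the triples $z\in T_0$ with $j(z)\to\infty$, repeatedly choose one with $j(z)$ largest and discard $\cB(z,M_{j(z)+6})$. By (R2), the chosen triples satisfy $\sum M_{j(z)}^2\gg n^2$, with a constant independent of $\kappa$. By (R1), the cells supplied by Proposition~\ref{prop:last} have the separation required in Proposition~\ref{prop:cells}. Their densities do not depend on $\kappa$, so we may choose first $\eps$ and then $\kappa$. By (P1) we may use one pair $k,S$ for all cells, since enlarging these preserves (C1)--(C3).

Proposition~\ref{prop:cells} now shows that $T$ is not wild. This contradicts the assumption made in Section~\ref{sec:distance}, so $\cX_s$ has no wild member. Starting from Lemma~\ref{lem:X2}, we obtain this for $s=1$ and then for $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
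We may assume that $n\to\infty$. Choose three points on each rich line, and colour $P$ randomly with three colours to obtain a dense system. By Theorem~\ref{thm:add} and Lemma~\ref{lem:shape}, a large subset lies on a cubic or is linear. In the first case we are done.

In the second case, Theorem~\ref{thm:tools}(a),(b) puts the lifts of a large subset in a grid of bounded rank $e$ and size $O(n)$. Its longest side has length $l\gg n^{1/e}$. Cut the grid into progressions along this side. For some two progressions, $\gg l^2$ triples have $\tilde a$ in the first and $\tilde b$ in the second. Then $\tilde c$ lies in a progression of length less than $2l$. These triples involve $\asymp l$ points lying on three lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Choose points $a,b,c,d$ on each rich line, keep a large family for which these lie in four disjoint classes, and project generically to the plane. Apply Theorem~\ref{thm:add} and Lemma~\ref{lem:shape} to the triples $(a,b,c)$, and then to the triples $(a,b,d)$ on the surviving lines.

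Suppose that both applications give general cubics. By Lemma~\ref{lem:tracks}(a), their tracks agree at both $a$ and $b$ for some surviving line. The cubics then coincide, and they meet in four points a line which is not a component. This is impossible.

So one of the two systems has a large linear subset. Projection preserves the coefficients of the relations, so this subset is also linear for suitable lifts in $\C^{d+1}$. The argument in the preceding proof gives the projected grid and the line.
\end{proof}

\end{document}
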